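\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}
\def\defi{\stackrel{\rm def}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Ruelle-Pollicott resonances for real analytic non-trapping maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider real analytic maps of a closed manifold of dimension $d$, which may be non-invertible and have critical points. Such a map is called non-trapping if its lift to the cotangent bundle has no bounded trajectory outside the zero section. We prove that its pull back operator is then conjugate to a trace class operator with exponentially decreasing matrix elements. This operator depends analytically on the map, and its eigenvalues, the Ruelle-Pollicott resonances, are $O(e^{-cn^{1/d}})$. Conversely, either the exponential decrease or the analytic dependence forces the map to be non-trapping. The non-trapping maps are those with the Lipschitz shadowing property. Among diffeomorphisms they are the structurally stable ones, and among rational maps the hyperbolic ones.
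\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the time correlation functions of a real analytic map $M:X\to X$ of a closed manifold of dimension $d$. In terms of the ``pull back operator'' $\hat M\varphi\defi\varphi\circ M$, the correlation of two observables is $C_{\phi,\varphi}(t)\defi\int_X\phi\,\hat M^t\varphi\,dx$. The operator $\hat M$ carries a wave packet located at $M(x)$ with frequency $\xi$ to the point $x$, where its frequency is $(D_xM)^\T\xi$. For a hyperbolic map this motion drives frequencies to infinity, much as a particle leaves an open quantum system. Guided by this analogy, Faure and Roy \cite{FR} conjugated $\hat M$ by an exponential weight $\hat A$ in Fourier space. They proved that $\hat R=\hat A\hat M\hat A^{-1}$ has exponentially decreasing matrix elements, and is therefore trace class, for expanding maps of the circle and for small perturbations of linear hyperbolic maps of $\mathbb{T}^2$. They also asked how far the method extends.

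We find its exact range. The condition is the one that scattering theory suggests: no trajectory in $T^*X$ may stay bounded, apart from those in the zero section. Under this ``non-trapping'' condition alone, we construct the trace class operator $\hat R$, and it depends analytically on the map (Theorem \ref{thm:main}). No invertibility, transitivity or splitting of the tangent bundle is assumed. The map may have critical points and several basic sets of different indices, and the observables live on the whole of $X$. Conversely, the exponential decrease of matrix elements implies non-trapping, and so does analytic dependence on the map in any Banach space (Theorem \ref{thm:converse}). For diffeomorphisms, the theorem of Faure and Roy thus holds precisely for the structurally stable ones.

The closest earlier work is by J\'ez\'equel \cite{J24}. For every real analytic \emph{Anosov diffeomorphism} he constructed a Hilbert space on which $\hat M$ and its complex perturbations are trace class, and he proved that there are $O(|\log\rho|^d)$ resonances of modulus at least $\rho$. For such maps, Theorems \ref{thm:main} and \ref{thm:concentration} below are in substance his. For expanding maps they go back to Ruelle \cite{Ru}, and explicit spectra on $\mathbb{T}^2$ are given in \cite{SBJ}. The dynamical determinant of an analytic hyperbolic basic set was studied by Rugh \cite{Rugh92,Rugh96} and Fried \cite{Fried}; see \cite{J26} for Gevrey flows. Their method controls the zeros of the determinant through auxiliary operators attached to a Markov partition. It does not give an operator on the functions on $X$, which must also describe the transitions between basic sets. In the $C^\infty$ category, quasi-compactness near one basic set is proved in \cite{BT,GL}. Resonances on the whole manifold were defined by Dang and Rivi\`ere \cite{DR} for Morse-Smale gradient flows, and by Meddane \cite{Med} for Axiom A flows with strong transversality, using a scale of Sobolev spaces. What is new here is the trace class theorem for all non-trapping maps, together with its converse.

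Several ingredients are borrowed. Escape functions entered this subject in \cite{FRS}. The link between unbounded cotangent trajectories and structural stability is due to Ma\~n\'e \cite{Ma77}; see also Lewowicz \cite{Lew}, and Berger and Kocsard \cite{BK} for a stability theory of endomorphisms. Our escape function is a minimal action over chains, in the manner of the Ma\~n\'e potential \cite{Ma97}. Analytic wave packets are classical \cite{Sj}, and were applied to Anosov systems in \cite{GBJ,J24}. We use explicit Gaussians of an ambient Euclidean space, so that no microlocal calculus is required.

The results are stated in Section \ref{sec:results}, where their short consequences are also proved. Section \ref{sec:proof} constructs the trace class operator. Section \ref{sec:converse} proves the converse.

\section{Statement of the results}\label{sec:results}

\subsection{Non-trapping maps}

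Let $X$ be a connected closed real analytic manifold of dimension $d\ge1$. By \cite{Mor} we may assume that it is an analytic submanifold of $\R^m$, $m>d$. We identify covectors with tangent vectors, so that $T_x^*X\subset\R^m$. Let $M:X\to X$ be any real analytic map.

A \textbf{cotangent trajectory} is a sequence $(x_j,\xi_j)\in T^*X$, indexed by an interval of $\Z$, such that
\begin{equation}\label{eq:traj}
x_{j+1}=M(x_j),\qquad \xi_j=(D_{x_j}M)^\T\xi_{j+1}.
\end{equation}
It is \textbf{trapped} if the $\xi_j$ are bounded and not all zero, and if either the interval is $\Z$, or the interval is $\N$ and $\xi_0=0$. (The second case can only occur if $M$ has critical points.) We call $M$ \textbf{non-trapping} if it has no trapped trajectory.

Expanding maps, Anosov diffeomorphisms and Anosov covering maps are non-trapping, since a non-zero covector grows exponentially in at least one direction of time. A product of non-trapping maps is non-trapping. Section \ref{sub:converse} gives further examples.

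\subsection{The trace class operator}

Fix a small $r>0$ and let $U\defi\{z\in\R^m:\operatorname{dist}(z,X)\le r\}$. The nearest point projection $p$ onto $X$ is analytic near $U$. We use on $X$ the measure defined by $\int_Xu\,dx=\int_Uu(p(z))\,dz$. It has a positive analytic density, so this choice is no restriction on correlations of analytic observables.

Let $X_\C\subset\C^m$ be a complexification of $X$. The map $p$ extends holomorphically to a complex neighborhood of $U$, with values in $X_\C$. For small $\sigma>0$, let $X_\sigma$ be the set of points of $X_\C$ at distance less than $\sigma$ from $X$, and let $\Oc_\sigma$ be the space of bounded holomorphic functions on $X_\sigma$, with the supremum norm. For small $f\in\Oc_\sigma^m$, real or complex, the perturbed map
\[
M_f\defi p\circ(M+f)
\]
is holomorphic and bounded on $X_\sigma$. It maps $X$ to itself if $f$ is real, and every analytic map close to $M$ has this form. We write $\hat M_f\varphi=\varphi\circ M_f$.

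Fourier modes are replaced by wave packets. For $\alpha=(x,\xi)\in\R^{2m}$ and $z\in\C^m$, with $z^2=\sum z_i^2$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$, set
\begin{align*}
g_\alpha(z)&\defi e^{i\xi\cdot(z-x)-\langle\xi\rangle(z-x)^2},\\
h_\alpha(z)&\defi c_m\langle\xi\rangle^{m/2}\Big(1-i\,\frac{\xi\cdot(z-x)}{\langle\xi\rangle}\Big)e^{-i\xi\cdot(z-x)-\langle\xi\rangle(z-x)^2},
\end{align*}
where $c_m=(2\pi)^{-m}(2/\pi)^{m/2}$. We use Dirac notation, with bilinear pairings:
\[
|\alpha\rangle\defi g_\alpha|_X,\qquad
\langle\tilde\alpha|u\rangle\defi\int_Uh_\alpha(z)\,u(p(z))\,dz,\qquad
\langle\phi|u\rangle\defi\int_X\phi\,u\,dx .
\]
The closure relation $\int|\alpha\rangle\langle\tilde\alpha|\,d\alpha=\Id$ holds, in the sense of Lemma \ref{lem:closure} below. Given a real function $G$ on $\R^{2m}$, we therefore put
\[
(\hat Au)(\alpha)\defi e^{G(\alpha)}\langle\tilde\alpha|u\rangle,\qquad
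\hat A^{-1}v\defi\int e^{-G(\alpha)}v(\alpha)|\alpha\rangle\,d\alpha ,
\]
and we define $\hat R_f=\hat A\hat M_f\hat A^{-1}$ as the integral operator with matrix elements
\begin{equation}\label{eq:R}
R_f(\alpha',\alpha)\defi e^{G(\alpha')-G(\alpha)}\langle\tilde\alpha'|\hat M_f|\alpha\rangle .
\end{equation}
This makes sense for complex $f$, because $g_\alpha$ is entire. We omit the index $f$ when $f=0$. Similarly $\langle\phi|\hat A^{-1}$ stands for the function $\alpha\mapsto e^{-G(\alpha)}\langle\phi|\alpha\rangle$.

\begin{center}\fbox{\parbox{0.96\textwidth}{
\begin{thm}\label{thm:main}
Let $M$ be non-trapping and let $\sigma>0$ be small enough. There are a continuous function $G$, with $|G(\alpha)|\le a|\xi|$, and constants $\varepsilon,c,C>0$ such that for all $f\in\Oc_\sigma^m$ with $\|f\|<\varepsilon$,
\begin{equation}\label{eq:decay}
|R_f(\alpha',\alpha)|\le C\exp\big(-c\,(|\xi|+|\xi'|+x^2+x'^2)\big).
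\end{equation}
The operator $\hat R_f$ is trace class in $L^2(\R^{2m})$, and $f\mapsto\hat R_f$ is holomorphic in trace norm. If $\phi,\varphi\in\Oc_\sigma$, then $\langle\phi|\hat A^{-1}$ and $\hat A\varphi$ belong to $L^2(\R^{2m})$, and for real $f_1,\dots,f_t$ of norm less than $\varepsilon$,
\begin{equation}\label{eq:corr}
\langle\phi|\hat M_{f_1}\cdots\hat M_{f_t}|\varphi\rangle=\big(\langle\phi|\hat A^{-1}\big)\hat R_{f_1}\cdots\hat R_{f_t}\big(\hat A|\varphi\rangle\big).
\end{equation}
\end{thm}}}\end{center}

The proof also shows that $\hat R^t$, $t\geq1$, has the continuous kernel
\begin{equation}\label{eq:kernel}
R^{(t)}(\alpha',\alpha)=e^{G(\alpha')-G(\alpha)}\langle\tilde\alpha'|\hat M^t|\alpha\rangle .
\end{equation}
The non-zero eigenvalues of $\hat R$ are the \textbf{Ruelle-Pollicott (R.P.) resonances} of $M$. By Proposition \ref{prop:trace} they depend only on $M$, and not on $\sigma$, $G$ or the embedding. In the rest of this subsection $M$ is non-trapping.

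\subsubsection{Dynamical correlation functions}

\begin{cor}
For analytic functions $\phi,\varphi$ on $X$ and every $\rho>0$,
\[
C_{\phi,\varphi}(t)=\sum_{|\lambda|\ge\rho}q_\lambda(t)\lambda^t+O(\rho^t),
\]
where $\lambda$ runs over the resonances and the $q_\lambda$ are polynomials. Each resonance has $q_\lambda\ne0$ for some analytic $\phi,\varphi$.
\end{cor}

\begin{proof}
Take $\sigma$ so small that $\phi,\varphi\in\Oc_\sigma$, and insert the spectral decomposition of the compact operator $\hat R$ in (\ref{eq:corr}). For the last claim, note that $\langle\tilde\alpha'|u\rangle=\langle\phi|u\rangle$, where the analytic function $\phi$ is the average of $h_{\alpha'}$ over the fibers of $p$. So (\ref{eq:kernel}) is a multiple of a correlation function. If $\lambda$ appeared in none of these, the kernel of $\hat R^2\Pi_\lambda$ would vanish, $\Pi_\lambda$ being the spectral projector. This is impossible for $\lambda\neq0$.
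\end{proof}

\subsubsection{Exponential concentration of the resonances near zero}

\begin{thm}\label{thm:concentration}
There are $c,C>0$ such that, for $\|f\|<\varepsilon$, the singular values $\mu_n$ and the eigenvalues $\lambda_n$ of $\hat R_f$, repeated with multiplicity and ordered by decreasing modulus, satisfy
\[
\mu_n\le Ce^{-cn^{1/d}},\qquad|\lambda_n|\le Ce^{-cn^{1/d}}\qquad(n\ge0).
\]
In particular the number $\mathcal N(\rho)$ of resonances of modulus at least $\rho$ is $O(|\log\rho|^d)$.
\end{thm}

The proof is in Section \ref{sub:accumulation}. The exponent involves the dimension $d$ of $X$, and not the dimension $m$ of the ambient space.

\subsubsection{Randomly perturbed operators}

Suppose that each iteration is followed by an independent random kick $v\in\R^m$, whose law $\mathbb P$ is supported in $|v|\le\delta<\varepsilon/2$. By (\ref{eq:corr}), the averaged correlations are governed by the powers of $\int\hat R_v\,d\mathbb P(v)$. By analyticity, this operator is within $O(\delta)$ of $\hat R$ in trace norm. Its non-zero eigenvalues therefore converge to the R.P. resonances as $\delta\to0$, whatever the law of the noise.

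\subsubsection{Trace formula}

\begin{prop}\label{prop:trace}
For every $t\ge1$,
\[
\Tr\hat R^t=\sum_{M^t(x)=x}\frac1{|\det(\Id-D_xM^t)|}.
\]
\end{prop}

\begin{proof}
If $D_xM^t$ had the eigenvalue $1$ at a fixed point of $M^t$, there would be a periodic, hence trapped, cotangent trajectory. So the fixed points are non-degenerate and finite in number. A trace class operator with a continuous kernel has for trace the integral of the kernel over the diagonal \cite{Bri}. By (\ref{eq:kernel}) and Lemma \ref{lem:closure},
\[
\Tr\hat R^t=\lim_{\Lambda\to\infty}\int_{|\xi|\le\Lambda}\langle\tilde\alpha|\hat M^t|\alpha\rangle\,d\alpha
=\lim_{\Lambda\to\infty}\int_U\delta_\Lambda\big(M^t(p(z))-z\big)\,dz ,
\]
where $\delta_\Lambda$ tends to the Dirac mass as a distribution, and to zero uniformly away from the origin. The zeros of $z\mapsto M^t(p(z))-z$ are the fixed points $x\in X$ of $M^t$. At such a point $D_x(M^t\circ p)=D_xM^t\oplus0$ in the splitting into tangent and normal spaces. A change of variables near each of them gives the result.
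\end{proof}

As an illustration, let $M$ be a Morse-Smale diffeomorphism, which is non-trapping by Theorem \ref{thm:converse}. Consider a periodic orbit $\gamma$ of period $q$, with multipliers $\kappa_1,\dots,\kappa_d$. Put $J=\prod_{|\kappa_i|>1}|\kappa_i|$ and $\nu_i=\kappa_i^{\pm1}$, the sign being such that $|\nu_i|<1$. The contribution of $\gamma$ to $\Tr\hat R^{qk}$ is $qJ^{-k}\prod_i(1-\nu_i^k)^{-1}$. Expanding the product, we see that the resonances are the $q$-th roots of the numbers $J^{-1}\nu_1^{n_1}\cdots\nu_d^{n_d}$, $n\in\N^d$, for all $\gamma$. Hence
\[
\mathcal N(\rho)\sim\frac{|\log\rho|^d}{d!}\sum_\gamma\frac{q^{d+1}}{\prod_i\big|\log|\kappa_i|\big|},\qquad\rho\to0 .
\]
Every $X$ carries analytic Morse-Smale diffeomorphisms, so the exponent in Theorem \ref{thm:concentration} is optimal on every manifold.

\subsection{The non-trapping condition is necessary}\label{sub:converse}

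The map $M$ has the \textbf{Lipschitz shadowing property} if there are $L,\delta_0>0$ such that, whenever $x_0,\dots,x_n\in X$ satisfy $|x_{j+1}-M(x_j)|\le\delta\le\delta_0$, there is $y\in X$ with $|M^j(y)-x_j|\le L\delta$ for $0\le j\le n$. In the next statement only constant perturbations $f=v$ are used.

\begin{center}\fbox{\parbox{0.96\textwidth}{
\begin{thm}\label{thm:converse}
For a real analytic map $M:X\to X$ the following are equivalent.
\begin{enumerate}
\item[(a)] $M$ is non-trapping.
\item[(b)] $M$ has the Lipschitz shadowing property.
\item[(c)] For some function $G$ with $|G(\alpha)|\le a\langle\xi\rangle$ and some $c,C>0$, the matrix elements satisfy $|R(\alpha',\alpha)|\le Ce^{-c(|\xi|+|\xi'|)}$.
\item[(d)] There are $\sigma>0$, a Banach space $\mathcal B$, linear maps $\iota:\Oc_\sigma\to\mathcal B$ and $\iota':\Oc_\sigma\to\mathcal B'$, and bounded operators $\hat L_v$ on $\mathcal B$, holomorphic in $v$ near $0\in\C^m$, such that for all $t\ge1$ and all real $v_j$ in a fixed neighborhood of $0$,
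\[
\langle\phi|\hat M_{v_1}\cdots\hat M_{v_t}|\varphi\rangle=\iota'(\phi)\big(\hat L_{v_1}\cdots\hat L_{v_t}\iota(\varphi)\big).
\]
\item[(e)] There are $\sigma,\varepsilon>0$ such that, for all $t\ge1$, all $\phi,\varphi\in\Oc_\sigma$ and all $v_j\in\R^m$ with $|v_j|\le1$, the Taylor series at $s=0$ of $\langle\phi|\hat M_{sv_1}\cdots\hat M_{sv_t}|\varphi\rangle$ has radius of convergence larger than $\varepsilon$.
\end{enumerate}
\end{thm}}}\end{center}

Condition (e) involves no function space. It says that the perturbation series of the correlation functions converge in a disc which does not shrink with time.

\begin{cor}\label{cor:classes}
The conditions (a)--(e) hold
\begin{enumerate}
\item for an analytic diffeomorphism, if and only if it is $C^1$ structurally stable;
\item for a transitive or volume preserving analytic diffeomorphism, if and only if it is Anosov;
\item for a rational map of degree at least $2$ on the Riemann sphere, if and only if it is hyperbolic.
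\end{enumerate}
\end{cor}

These results are proved in Section \ref{sec:converse}.

\paragraph{Remark.}
The mere existence of a trace class conjugate does not imply non-trapping. Let $B\in SL(4,\Z)$ have the irreducible characteristic polynomial $z^4-z^3-z^2-z+1$. Its roots are $\theta>1$, $\theta^{-1}$, and two numbers of modulus one. The map $M=B^\T$ of $\mathbb T^4$ has trapped trajectories, and $\hat M|n\rangle=|Bn\rangle$ on Fourier modes. Take an eigenform of $B$ for $\theta^{\pm1}$ with coefficients in $\Z[\theta]$. Its value at $n\in\Z^4\setminus\{0\}$ is a non-zero algebraic integer whose conjugates are $O(|n|)$. This gives Katznelson's estimate \cite{Kat}: $|B^jn|\ge c\,\theta^{|j|}|n|^{-3}$. On each non-zero orbit, put $G=0$ at a point $n_0$ of minimal norm, and extend it by $G(Bn)=G(n)-5\log|n|$. Put $G(0)=0$. For $n=B^jn_0$ the estimate gives $|j|\le C\log(2|n|)$, and so $|G(n)|\le C\log^2(2|n|)$. With $\hat A|n\rangle=e^{G(n)}|n\rangle$ we obtain $\hat R|n\rangle=|n|^{-5}|Bn\rangle$ for $n\ne0$, which is trace class.

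\section{Non-trapping maps}\label{sec:proof}

We now prove Theorems \ref{thm:main} and \ref{thm:concentration}. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Matrix elements of the operator $\hat M$}

The non-trapping condition is not used in this subsection.

\subsubsection{Closure relation}

For $\Lambda>0$ and $y\in\R^m$ let
\[
\delta_\Lambda(y)\defi(2\pi)^{-m}e^{-\langle\Lambda\rangle y^2/2}\int_{|\xi|\le\Lambda}e^{i\xi\cdot y}\,d\xi .
\]

\begin{lem}\label{lem:closure}
We have $\int_{|\xi|\le\Lambda}g_\alpha(z)h_\alpha(z')\,d\alpha=\delta_\Lambda(z-z')$. As $\Lambda\to\infty$, $\delta_\Lambda$ tends to the Dirac mass as a distribution, and to zero uniformly outside any neighborhood of $0$. For $u\in C^\infty(X)$,
\begin{equation}\label{eq:closure}
\int_{|\xi|\le\Lambda}|\alpha\rangle\langle\tilde\alpha|u\rangle\,d\alpha\longrightarrow u\quad\text{uniformly on }X.
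\end{equation}
\end{lem}

\begin{proof}
Put $y=z-z'$. Since $(z-x)^2+(z'-x)^2=2(x-\frac{z+z'}2)^2+\frac12y^2$, a Gaussian integration gives
\begin{equation}\label{eq:xint}
\int g_\alpha(z)h_\alpha(z')\,dx=(2\pi)^{-m}\Big(1+\frac{i\,\xi\cdot y}{2\langle\xi\rangle}\Big)e^{i\xi\cdot y-\langle\xi\rangle y^2/2}.
\end{equation}
By the divergence theorem, $iy^2\int_{|\xi|\le\Lambda}e^{i\xi\cdot y}d\xi=\Lambda^{-1}\int_{|\xi|=\Lambda}(\xi\cdot y)\,e^{i\xi\cdot y}dS$. It follows that $\partial_\Lambda\delta_\Lambda(y)$ is the integral of (\ref{eq:xint}) over the sphere $|\xi|=\Lambda$. This proves the first claim.

The Fourier transform of $\delta_\Lambda$ is the convolution of the indicator function of the ball of radius $\Lambda$ with the Gaussian probability density of variance $\langle\Lambda\rangle$. It takes values in $[0,1]$ and tends to $1$ pointwise. Hence $\delta_\Lambda*w\to w$ uniformly for $w\in C_c^\infty(\R^m)$. Moreover $|\delta_\Lambda(y)|\le C\Lambda^me^{-\Lambda y^2/2}$. The left side of (\ref{eq:closure}) is the restriction to $X$ of $\delta_\Lambda*(1_U\,u\circ p)$. We conclude by writing $1_U\,u\circ p$ as the sum of a function in $C_c^\infty$ and of a bounded function with compact support which vanishes near $X$.
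\end{proof}

\subsubsection{Localization of the matrix elements}

For $z\in U$, let $P(z)$ be the orthogonal projector onto $T_{p(z)}X$. This tangent space is the range of both $D_zp$ and $(D_zp)^\T$, and $D_zp=P(z)$ for $z\in X$. The matrix
\[
Q(z)\defi P(z)+\big(r^2-(z-p(z))^2\big)\big(\Id-P(z)\big)
\]
is analytic in $z$ and symmetric. It is positive definite in the interior of $U$, and equal to $P(z)$ on $\partial U$.

Let $F$ be either $M$ or the identity of $X$, and put $\tilde F=F\circ p$. For $\alpha=(x,\xi)$ and $\alpha'=(x',\xi')$ write
\[
\omega=|\xi|+|\xi'|,\qquad w(z)=(D_z\tilde F)^\T\xi-\xi',\qquad \varrho(y,y')=\min(|y-y'|^2,1).
\]
The ``cost'' of the transition from $\alpha$ to $\alpha'$ is
\begin{equation}\label{eq:cost}
E_F(\alpha',\alpha)\defi\min_{z\in U}\Big(\frac{w(z)\cdot Q(z)w(z)}{\omega}+|\xi'|\,\varrho(z,x')+|\xi|\,\varrho(\tilde F(z),x)\Big),
\end{equation}
with $E_F=0$ if $\omega=0$. Since $|w|\le C\omega$, we have $0\le E_F\le C\omega$. The cost is homogeneous of degree one in $(\xi,\xi')$. It is Lipschitz in $\alpha'$ on bounded sets, uniformly in $\alpha$. It does not depend on the position of an argument whose frequency vanishes, and we denote such an argument by $0$. The cost $E_M$ vanishes on each step of a cotangent trajectory.

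\begin{prop}[``Non stationary phase'']\label{prop:phase}
There are $C,C_0,\tau_0,\varepsilon_0>0$ such that for $0<\tau\le\tau_0$, $\|f\|\le\varepsilon_0$ and $u\in\Oc_{\sigma/2}$,
\begin{align}
|\langle\tilde\alpha'|\hat M_f|\alpha\rangle|&\le C\langle\xi'\rangle^{m/2}\,e^{-\tau E_M(\alpha',\alpha)+C_0(\tau^2+\|f\|)\omega-(x^2+x'^2)/10},\label{eq:p1}\\
|\langle\tilde\alpha|u\rangle|&\le C\|u\|\langle\xi\rangle^{m/2}\,e^{-\tau E_M(\alpha,0)+C_0\tau^2|\xi|-x^2/10},\label{eq:p2}\\
|\langle u|\alpha\rangle|&\le C\|u\|\,e^{-\tau E_{\Id}(0,\alpha)+C_0\tau^2|\xi|-x^2/10}.\label{eq:p3}
\end{align}
\end{prop}

\begin{proof}
We start with (\ref{eq:p1}), so that $F=M$. The matrix element is $\int_UH(z)\,dz$, where $H(z)=h_{\alpha'}(z)\,g_\alpha(M_f(p(z)))$. Consider the vector field $V=Qw/\omega$, with $V=0$ if $\omega=0$. It is real on $U$, and it is holomorphic and bounded on a fixed complex neighborhood of $U$, uniformly in $\alpha,\alpha'$. It is tangent to $\partial U$, because there it lies in the range of $P(z)$, which is orthogonal to the normal $z-p(z)$.

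The flow $\Phi_s$ of $V$ therefore preserves $U$ for real $s$, and
\[
\int_UH(z)\,dz=\int_UH(\Phi_s(z))\det D_z\Phi_s\,dz .
\]
The right side is holomorphic in $s$ in a disc of fixed radius. So the identity holds for $s=i\tau$, $0<\tau\le\tau_0$, with some fixed $\tau_0\le1/4$. The determinant is bounded. The points $\zeta=\Phi_{i\tau}(z)$ and $\eta=M_f(p(\zeta))$ satisfy
\[
\zeta=z+i\tau V(z)+O(\tau^2),\qquad
\eta=\tilde M(z)+i\tau D_z\tilde M\,V(z)+O(\tau^2+\|f\|).
\]
The oscillating factors of $H(\zeta)$ thus contribute
\[
\re\big(i\xi\cdot(\eta-x)-i\xi'\cdot(\zeta-x')\big)=-\tau\,\frac{w\cdot Qw}{\omega}+O\big((\tau^2+\|f\|)\omega\big).
\]
For the Gaussian factors we use $\re(y+b)^2\ge\frac12|y|^2-3|b|^2$, valid for real $y$ and complex $b$. As $U$ is bounded, this gives
\begin{align*}
\langle\xi'\rangle\re(\zeta-x')^2&\ge\tfrac14|\xi'|\,\varrho(z,x')+\tfrac18x'^2-C\tau^2\omega-C,\\
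\langle\xi\rangle\re(\eta-x)^2&\ge\tfrac14|\xi|\,\varrho(\tilde M(z),x)+\tfrac18x^2-C(\tau^2+\|f\|)\omega-C.
\end{align*}
The prefactor of $h_{\alpha'}$ is at most $C\langle\xi'\rangle^{m/2}(1+|x'|)$. Since $\tau\le1/4$, these bounds together give (\ref{eq:p1}).

For (\ref{eq:p2}) we repeat the argument with the factor $g_\alpha\circ M_f\circ p$ replaced by $u\circ p$, and with its frequency set to zero. For (\ref{eq:p3}) we take $F=\Id$, replace $h_{\alpha'}$ by $u\circ p$, and set $\xi'=0$. In both cases $|u(p(\zeta))|\le\|u\|$, because $p(\zeta)\in X_{\sigma/2}$ if $\tau_0$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection{Idea of the proof}

In view of (\ref{eq:p1}), we need a function $G_0$ such that $G_0(\alpha')-G_0(\alpha)\le KE_M(\alpha',\alpha)-\omega$. It should decrease along the cotangent dynamics, and increase elsewhere by no more than a multiple of the cost. Such a function can exist only if a chain of transitions which leaves the zero section and returns to it has a cost comparable to the sum of its frequencies. We show that non-trapping gives this property. We then define $G_0(\alpha)$ as the least action of a chain joining $\alpha$ to the zero section. Stable and unstable directions never appear, which is why critical points cause no difficulty.

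\subsubsection{The cost of a chain}

Define $E(\alpha',\alpha)=E_M(\alpha',\alpha)$ if $\xi'\ne0$, and $E=\min(E_M,E_{\Id})$ if $\xi'=0$. (The term $E_{\Id}$ is included to deal with the test function $\phi$.)

\begin{lem}\label{lem:chain}
If $M$ is non-trapping, there is $K>0$ such that every sequence $\alpha_j=(x_j,\xi_j)\in\R^{2m}$, $j\in\Z$, with finitely many non-zero $\xi_j$, satisfies
\begin{equation}\label{eq:chain}
\sum_j\big(|\xi_j|+|\xi_{j+1}|\big)\le K\sum_jE(\alpha_j,\alpha_{j+1}).
\end{equation}
\end{lem}

\begin{proof}
Write $E_j=E(\alpha_j,\alpha_{j+1})$. We first show that there is an integer $\ell\geq1$ such that, for every sequence,
\begin{equation}\label{eq:window}
|\xi_0|\le\tfrac12\max_{|j|\le\ell}|\xi_j|+\ell\sum_{|j|<\ell}E_j .
\end{equation}
Suppose not. By homogeneity, for each $\ell$ there is a sequence with $|\xi_0|=1$, with $|\xi_j|<2$ for $|j|\le\ell$, and with $\sum_{|j|<\ell}E_j<1/\ell$. Let $F_j\in\{M,\Id\}$ and $z_j\in U$ realize the minimum which defines $E_j$. Along a diagonal subsequence, for each $j\in\Z$, the vectors $\xi_j$ and $z_j$ converge and $F_j$ is eventually constant. We keep the same letters for the limits. From (\ref{eq:cost}) we obtain:
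\begin{enumerate}
\item[(i)] $Q(z_j)\big((D_{z_j}\tilde F_j)^\T\xi_{j+1}-\xi_j\big)=0$ for all $j$;
\item[(ii)] if $\xi_j\ne0$, then $F_j=M$ and $z_j=\tilde F_{j-1}(z_{j-1})\in X$, since both points are the limit of $x_j$.
\end{enumerate}
If $\xi_j\ne0$, then $Q(z_j)$ is invertible by (ii), so $\xi_j=(D_{z_j}\tilde M)^\T\xi_{j+1}$. In particular $\xi_j$ is tangent to $X$ at $z_j$, and $\xi_{j+1}\ne0$. Since $\xi_0\neq0$, the set $\{j:\xi_j\ne0\}$ is either $\Z$ or a half-line $\{j>k\}$. On this set $(z_j,\xi_j)$ is a bounded cotangent trajectory. If the set is $\Z$, this trajectory is trapped.

In the other case $\xi_k=0$. Let $y=p(z_k)$, so that $F_k(y)=z_{k+1}$. The vector
\[
(D_{z_k}\tilde F_k)^\T\xi_{k+1}=(D_{z_k}p)^\T(D_yF_k)^\T\xi_{k+1}
\]
lies in $T_yX$, on which $Q(z_k)$ is the identity. By (i) it vanishes. As $(D_{z_k}p)^\T$ is injective on $T_yX$, we get $(D_yF_k)^\T\xi_{k+1}=0$. Since $\xi_{k+1}$ is a non-zero tangent vector, $F_k$ is not the identity. So $F_k=M$, and $(y,0)$ followed by $(z_j,\xi_j)_{j>k}$ is a trapped trajectory. Both cases contradict the hypothesis, and (\ref{eq:window}) is proved.

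Now put $b_k=\ell\sum_{|j-k|<\ell}E_j$. We apply (\ref{eq:window}) at every index and iterate it. Since the $\xi_j$ are bounded,
\[
|\xi_j|\le\sum_{n\ge0}2^{-n}\max_{|k-j|\le n\ell}b_k .
\]
Summing over $j$ gives $\sum_j|\xi_j|\le\sum_n2^{-n}(2n\ell+1)\sum_kb_k$, which is (\ref{eq:chain}).
\end{proof}

\subsubsection{The escape function}

Define
\[
G_0(\alpha)\defi\inf\sum_{j=0}^{n-1}\big(KE_M(\alpha_j,\alpha_{j+1})-|\xi_j|-|\xi_{j+1}|\big),
\]
where the infimum is over all $n\ge1$ and all chains $\alpha_0,\dots,\alpha_n$ with $\alpha_0=\alpha$ and $\xi_n=0$.

\begin{lem}\label{lem:escape}
The function $G_0$ is finite and continuous, $|G_0(\alpha)|\le C|\xi|$, and
\begin{align}
G_0(\alpha')-G_0(\alpha)&\le KE_M(\alpha',\alpha)-\omega,\label{eq:g1}\\
G_0(\alpha)&\le KE_M(\alpha,0)-|\xi|,\label{eq:g2}\\
-G_0(\alpha)&\le KE_{\Id}(0,\alpha)-|\xi|.\label{eq:g3}
\end{align}
\end{lem}

\begin{proof}
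A chain of length one gives (\ref{eq:g2}). To get (\ref{eq:g3}), extend any chain by zero frequencies on both sides and apply Lemma \ref{lem:chain}, using $E\le E_{\Id}$ for the step $j=-1$ and $E\le E_M$ for the others. These two bounds give $|G_0|\le C|\xi|$. Placing $\alpha'$ in front of a chain which starts at $\alpha$ gives (\ref{eq:g1}). Finally, $G_0$ is an infimum of functions of the form $\alpha\mapsto KE_M(\alpha,\alpha_1)-|\xi|+\text{const}$. These are uniformly Lipschitz on bounded sets, so $G_0$ is continuous.
\end{proof}

\subsubsection{Exponential decrease of the matrix elements}

Choose
\[
\tau=\min\Big(\tau_0,\frac1{4C_0K}\Big),\qquad
\varepsilon=\min\Big(\varepsilon_0,\frac{\tau}{4C_0K}\Big),\qquad
G=\frac\tau K\,G_0 .
\]
When we combine (\ref{eq:p1}) with (\ref{eq:g1}), the terms in $E_M$ cancel. For $\|f\|<\varepsilon$ there remains
\[
|R_f(\alpha',\alpha)|\le C\langle\xi'\rangle^{m/2}\exp\Big(-\frac{\tau}{2K}\,\omega-\frac{x^2+x'^2}{10}\Big),
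\]
which proves (\ref{eq:decay}). In the same way, (\ref{eq:p2}) with (\ref{eq:g2}), and (\ref{eq:p3}) with (\ref{eq:g3}), give
\begin{equation}\label{eq:Abounded}
|(\hat Au)(\alpha)|+|e^{-G(\alpha)}\langle u|\alpha\rangle|\le C\|u\|_{\Oc_{\sigma/2}}\,e^{-c(|\xi|+x^2)} .
\end{equation}
So $\hat A\varphi$ and $\langle\phi|\hat A^{-1}$ are in $L^2$.

Let $f$ be real, and let $u\in C^\infty(X)$ be such that $\hat Au\in L^2$. The linear forms $\langle\tilde\alpha'|\hat M_f$ and $\langle\phi|$ are continuous on $C^0(X)$, so we may apply them to (\ref{eq:closure}). By (\ref{eq:decay}) and (\ref{eq:Abounded}) the resulting integrals converge absolutely, and we find
\begin{equation}\label{eq:inter}
\hat A\hat M_fu=\hat R_f\hat Au,\qquad\langle\phi|u\rangle=\big(\langle\phi|\hat A^{-1}\big)\hat Au .
\end{equation}
In particular $\hat M_fu$ is again smooth with $\hat A\hat M_fu\in L^2$. An induction starting from $u=\varphi$ gives (\ref{eq:corr}). An induction starting from $u=\hat M|\alpha\rangle$, for which $\hat Au=e^{G(\alpha)}R(\cdot,\alpha)$, gives (\ref{eq:kernel}).

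\subsubsection{Trace class operator}

By (\ref{eq:decay}), $\hat R_f$ is Hilbert-Schmidt. The bound on its singular values proved in the next subsection shows that it is trace class, with a trace norm bounded for $\|f\|<\varepsilon$. Its matrix elements are holomorphic in $f$. By dominated convergence, so is $\Tr(\hat B\hat R_f)$ for every operator $\hat B$ of finite rank. These linear forms determine the trace norm, so the bounded map $f\mapsto\hat R_f$ is holomorphic in trace norm. This completes the proof of Theorem \ref{thm:main}.

\subsection{Exponential accumulation of the resonances}\label{sub:accumulation}

We prove Theorem \ref{thm:concentration} by a min-max argument with Taylor expansions, in the spirit of \cite{GLZ}. Let $v\in L^2(\R^{2m})$ and $\Lambda>0$. Write $v=v_1+v_2$, where $v_1$ is the part supported in $|\xi|\le\Lambda$. By (\ref{eq:decay}), $\|\hat R_fv_2\|\le Ce^{-c\Lambda}\|v\|$. For the other part, $\hat R_fv_1=\hat Au$ with
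\[
u=\int_{|\xi|\le\Lambda}e^{-G(\alpha)}v(\alpha)\;g_\alpha\circ M_f\,d\alpha .
\]
On a bounded subset of $\C^m$ we have $|g_\alpha|\le e^{C\langle\xi\rangle-x^2/2}$. Hence $u\in\Oc_\sigma$, and $\|u\|_{\Oc_\sigma}\le Ce^{C_1\Lambda}\|v\|$ for some $C_1>0$.

Choose finitely many holomorphic charts of $X_\sigma$, modelled on the unit ball of $\C^d$, such that the concentric balls of radius $1/2$ cover $X_{\sigma/2}$. Given $k\ge1$, require that $u$ vanish to order $k$ at the center of each chart. These are at most $Ck^d$ continuous linear conditions on $v$. When they hold, the Schwarz lemma gives $\|u\|_{\Oc_{\sigma/2}}\le2^{-k}\|u\|_{\Oc_\sigma}$. By (\ref{eq:Abounded}),
\[
\|\hat R_fv\|\le C\big(2^{-k}e^{C_1\Lambda}+e^{-c\Lambda}\big)\|v\| .
\]
With $\Lambda=k/(2C_1)$ the right side is at most $Ce^{-ck}\|v\|$. This holds on a closed subspace of codimension at most $Ck^d$, so the min-max principle gives $\mu_n\le Ce^{-cn^{1/d}}$. Weyl's inequality $|\lambda_n|^{n+1}\le\mu_0\cdots\mu_n$ gives the same bound for $|\lambda_n|$, with a smaller $c$. \qed

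\section{Necessity of the non-trapping condition}\label{sec:converse}

We now prove Theorem \ref{thm:converse}. Theorem \ref{thm:main} shows that (a) implies (c) and (d). Condition (d) implies (e), because a product of holomorphic operator families is holomorphic on their common disc. It remains to show that (a) implies (b), and that each of (b), (c), (e) implies (a).

\subsection{An inequality along trajectories}

Consider the following property: there is $L_1\geq1$ such that every finite cotangent trajectory $(x_j,\xi_j)_{0\le j\le n}$ satisfies
\begin{equation}\label{eq:H}
S\defi\sum_{j=1}^n|\xi_j|\le L_1\big(|\xi_0|+|\xi_n|\big).
\end{equation}
It implies that $M$ is non-trapping. Indeed, along a trapped trajectory (\ref{eq:H}) would make $\sum|\xi_j|$ finite. So $\xi_j$ would tend to zero at each infinite end, and (\ref{eq:H}) would then force all the $\xi_j$ to vanish.

Given a finite cotangent trajectory, put $v_j=\xi_j/|\xi_j|$, with $v_j=0$ if $\xi_j=0$, and define
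\[
\Psi_s\defi M_{sv_n}\circ\cdots\circ M_{sv_1},\qquad
\Theta(x)\defi\xi_n\cdot M^n(x)-\xi_0\cdot x\quad(x\in X).
\]
The chain rule and (\ref{eq:traj}) give
\begin{equation}\label{eq:two}
d_{x_0}\Theta=0,\qquad
\xi_n\cdot\partial_s\Psi_s(x_0)\big|_{s=0}=\sum_{j=1}^n\xi_j\cdot v_j=S .
\end{equation}
In the limits taken below, the trajectory is fixed. Error terms may depend on it, but the constant $L_1$ that we obtain will not.

\subsection{Lipschitz shadowing}

\paragraph{(b) implies (a).} We linearize the shadowing property, as in \cite{PT}. For small $s>0$, the successive images of $x_0$ under $M_{sv_1},\dots,M_{sv_n}$ form a pseudo-orbit with jumps at most $2s$. So there is $y\in X$ with $|y-x_0|\le2Ls$ and $|M^n(y)-\Psi_s(x_0)|\le2Ls$. By (\ref{eq:two}),
\[
\xi_n\cdot(\Psi_s(x_0)-x_n)=sS+O(s^2),\qquad
\xi_n\cdot(M^n(y)-x_n)=\xi_0\cdot(y-x_0)+O(s^2).
\]
Subtracting, dividing by $s$ and letting $s\to0$, we obtain (\ref{eq:H}) with the constant $2L$.

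\paragraph{(a) implies (b).} Let $x_0,\dots,x_n$ be a pseudo-orbit with jumps at most $\delta$, and let $B_j=D_{x_j}\tilde M$. Take arbitrary $\xi_1,\dots,\xi_n\in\R^m$, and $\xi_j=0$ for the other indices. The choice $z=x_j$ in (\ref{eq:cost}) gives, for $0\le j\le n$,
\[
E(\alpha_j,\alpha_{j+1})\le C|\xi_j-B_j^\T\xi_{j+1}|+\delta^2|\xi_{j+1}| .
\]
If $K\delta^2\le1$, Lemma \ref{lem:chain} yields
\begin{equation}\label{eq:dual}
\sum_{j=1}^n|\xi_j|\le L_0\sum_{j=0}^n|\xi_j-B_j^\T\xi_{j+1}| ,
\end{equation}
with $L_0$ independent of the pseudo-orbit. For $u=(u_0,\dots,u_n)$ small in the norm $\max_j|u_j|$, put
\[
\mathcal F(u)_j=x_j+u_j-\tilde M(x_{j-1}+u_{j-1}),\qquad1\le j\le n .
\]
The transpose of $D\mathcal F(0)$ is $\xi\mapsto(\xi_j-B_j^\T\xi_{j+1})_{0\le j\le n}$. By duality, (\ref{eq:dual}) says that every $b$ has a preimage under $D\mathcal F(0)$ of norm at most $L_0\|b\|$. Moreover $\|\mathcal F(0)\|\le\delta$. If $\delta$ is small, independently of $n$, then $\|D\mathcal F(u)-D\mathcal F(0)\|\le1/(2L_0)$ for $\|u\|\le2L_0\delta$.

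Starting from $u=0$, subtract repeatedly from $u$ such a preimage of $\mathcal F(u)$. Each step at least halves $\|\mathcal F(u)\|$, so the process converges to a zero of $\mathcal F$ with $\|u\|\le2L_0\delta$. The point $y=p(x_0+u_0)$ satisfies $|y-x_0|\le4L_0\delta$, and $M^j(y)=x_j+u_j$ for $1\le j\le n$. This proves (b).

\subsection{Exponential decrease of the matrix elements}

We show that (c) implies (a). Consider first a finite cotangent trajectory with $\xi_0\ne0$, so that no $\xi_j$ vanishes. Put $\alpha_j=(x_j,k\xi_j)$ with $k\to\infty$. In the integral $\langle\tilde\alpha_j|\hat M|\alpha_{j+1}\rangle$ substitute $z=x_j+k^{-1/2}y$. The linear terms of the phase cancel by (\ref{eq:traj}), and the integrand is dominated by $C(1+|y|)e^{-|\xi_j|y^2}$. The matrix element therefore converges to
\[
c_m|\xi_j|^{m/2}\int_{\R^m}\exp\Big(-|\xi_j|y^2-|\xi_{j+1}|(D_{x_j}\tilde M\,y)^2+\frac i2\,\xi_{j+1}\cdot D^2_{x_j}\tilde M(y,y)\Big)\,dy .
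\]
This is not zero, since the real part of the quadratic form is negative definite. So (c) gives
\[
G(\alpha_j)-G(\alpha_{j+1})\le-ck|\xi_{j+1}|+O(1).
\]
We sum over $0\le j<n$, use $|G|\le a\langle\xi\rangle$, divide by $k$ and let $k\to\infty$. The result is $cS\le a(|\xi_0|+|\xi_n|)$.

If no iterate of $M$ is constant, then by analyticity and connectedness the trajectories with $\xi_0\ne0$ are dense among those of a given length. So (\ref{eq:H}) holds for all of them. If some iterate $M^q$ is constant, then $\xi_j=(D_{x_j}M^q)^\T\xi_{j+q}=0$ along any trajectory indexed by $\N$ or $\Z$. In both cases $M$ is non-trapping.

\subsection{Analyticity of the correlation functions}

We show that (e) implies (a). We may assume that $\varepsilon<r$, so that $\Psi_s$ is a real map of $X$ for $s\in[-\varepsilon,\varepsilon]$. The Taylor coefficients of $s\mapsto\langle\phi|\varphi\circ\Psi_s\rangle$ are continuous bilinear forms on $\Oc_\sigma$. By (e) and the uniform boundedness principle, the $j$-th one has norm $O(\varepsilon^{-j})$. Hence this function extends holomorphically to $|s|\le\varepsilon/2$, where it is bounded by $C_2\|\phi\|\|\varphi\|$. The constant $C_2$ may depend on the trajectory.

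Fix a Schwartz function $\chi\ge0$ on $\R^m$, with $\chi(0)>0$, whose Fourier transform has compact support. For large $k$ let $\chi_k(x)=Z_k^{-1}\chi(k^{2/3}(x-x_0))$, normalized by $\int_X\chi_k\,dx=1$. Then $Z_k\ge ck^{-2d/3}$, and
\begin{equation}\label{eq:chi}
\int_X|x-x_0|^2\chi_k\,dx=O(k^{-4/3}),\qquad\|\chi_k\|_{\Oc_\sigma}\le e^{Ck^{2/3}} .
\end{equation}
We take as observables $\phi=\chi_ke^{-ik\xi_0\cdot x}$ and $\varphi=e^{ik\xi_n\cdot x}$, and we put $I_k(s)=\langle\phi|\varphi\circ\Psi_s\rangle$. For real $s$ we have $|I_k(s)|\le1$. On the disc $|s|\le\varepsilon/2$ we have $|I_k(s)|\le e^{\beta_k}$, where
\[
\beta_k=k\sigma\big(|\xi_0|+|\xi_n|\big)+C_3k^{2/3}\ge1
\]
and $C_3$ does not depend on $k$. The maximum principle in the upper and lower half-discs gives
\[
\log|I_k(s)|\le\frac{2\beta_k}\pi\Big|\arg\frac{\varepsilon+2s}{\varepsilon-2s}\Big|\le\frac{8\beta_k|s|}{\pi\varepsilon}.
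\]
So $|I_k|\le e^{2/\pi}<2$ on the circle $|s|=\varepsilon/(4\beta_k)$, and by Cauchy's inequality
\begin{equation}\label{eq:bern}
|I_k'(0)|\le8\beta_k/\varepsilon .
\end{equation}
On the other hand,
\[
I_k'(0)=ik\int_X\chi_k(x)\,e^{ik\Theta(x)}\;\xi_n\cdot\partial_s\Psi_s(x)\big|_{s=0}\,dx .
\]
By (\ref{eq:two}) we have $k|\Theta(x)-\Theta(x_0)|\le Ck|x-x_0|^2$. By (\ref{eq:chi}), the mean of this quantity against $\chi_k$ is $O(k^{-1/3})$. Therefore $|I_k'(0)|/k\to S$, and (\ref{eq:bern}) gives
\[
S\le\frac{8\sigma}{\varepsilon}\big(|\xi_0|+|\xi_n|\big).
\]
This is (\ref{eq:H}), and Theorem \ref{thm:converse} is proved. \qed

\subsection{Proof of Corollary \ref{cor:classes}}

Pilyugin and Tikhomirov \cite{PT} proved that a $C^1$ diffeomorphism of a closed manifold is structurally stable if and only if it has the Lipschitz shadowing property for pseudo-orbits indexed by $\Z$. For a diffeomorphism this is equivalent to our definition: a finite pseudo-orbit can be continued by true orbits, and the converse follows by compactness. This proves 1. A structurally stable diffeomorphism satisfies Axiom A \cite{Ma88}. If it is transitive or preserves a volume, every point is non-wandering, so it is Anosov. Since Anosov diffeomorphisms are non-trapping, this proves 2.

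Let $M$ be a rational map of degree at least $2$. It is hyperbolic, that is, expanding on its Julia set, if and only if every critical orbit converges to an attracting cycle. In that case every orbit outside the Julia set also converges to an attracting cycle \cite[Theorem 19.1]{Mil}. We use the round metric, for which $|\xi_j|=\|D_{x_j}M^n\|\,|\xi_{j+n}|$.

Suppose that $M$ is hyperbolic and has a trapped trajectory, with $\xi_j\ne0$. Then $\|D_{x_j}M^n\|$ does not tend to zero, so $x_j$ lies in the Julia set, and so does the whole orbit. This set contains no critical point, so the trajectory is indexed by $\Z$. But then expansion gives $|\xi_{j-n}|\to\infty$, a contradiction.

Suppose conversely that $M$ is non-trapping, so that (b) and hence (\ref{eq:H}) hold. Let $x_0$ be a critical point. For any choice of $\xi_n$ we have $\xi_0=0$, so the partial sums $S_k=\sum_{j\le k}|\xi_j|$ satisfy $S_k\le L_1|\xi_k|$. Thus $S_{k-1}\le(1-1/L_1)S_k$, and
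\[
\|D_{x_j}M^{n-j}\|\le L_1(1-1/L_1)^{n-j},\qquad1\le j\le n .
\]
So there are $q$ and $\delta>0$ such that $M^q$ is $\frac12$-Lipschitz on the ball of radius $\delta$ around each $x_j$, $j\ge1$. By compactness, $x_{j+lq}$ is within $\delta/2$ of $x_j$ for some $j,l\ge1$. Then $M^{lq}$ is a contraction of the ball around $x_j$ into itself, and the critical orbit converges to an attracting cycle. This proves 3. \qed

\section{Conclusion}

We have identified the real analytic maps whose pull back operator can be conjugated, by an exponential weight in phase space, to a trace class operator with exponentially decreasing matrix elements. They are the non-trapping maps. The same class is singled out by Lipschitz shadowing, and by the convergence of perturbation series in a disc independent of time. One estimate, Lemma \ref{lem:chain}, gives both the escape function and the shadowing orbits.

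Some limitations should be pointed out. The constant $K$ comes from a compactness argument, so the rates in Theorems \ref{thm:main} and \ref{thm:concentration} are not explicit, and we obtain an asymptotic formula for $\mathcal N(\rho)$ only for Morse-Smale diffeomorphisms. The noise that we consider has bounded support, unlike the Gaussian noise of \cite{FR}. Finally, condition (e) allows the perturbation to change at each step. We do not know whether a radius of convergence uniform in time for all time-independent analytic perturbations already implies non-trapping.

\end{document}
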